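# Every polyhedron has an acute triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polyhedron in $\mathbb R^3$ has a face-to-face triangulation into tetrahedra whose dihedral angles are all less than $90^\circ$. It also has arbitrarily fine triangulations whose dihedral angles stay uniformly below $90^\circ$.

## 1. Introduction

A simplex is *acute* if all its dihedral angles are less than $90^\circ$. Triangulations are always face-to-face, and new vertices are allowed. Acute meshes are sought in numerical analysis because they give discrete maximum principles [CR, BKKS].

Hass and Trnkova [HT] construct acute meshes approximating a surface by slicing a tetrahedral tiling, which is not itself acute. For surfaces, existence is well understood. Burago and Zalgaller [BZ] proved that every polyhedral surface has an acute subdivision, and Colin de Verdière and Marin [CM] found the optimal limiting angles on smooth surfaces.

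For solids, the best previous results concern special shapes.

- Eppstein, Sullivan and Üngör [ESU] acutely triangulated $\mathbb R^3$ and a slab, and posed the problem for general domains.
- VanderZee, Hirani, Zharnitsky and Guoy [VHZG] acutely triangulated the cube by computer.
- Kopczyński, Pak and Przytycki [KPP] did so independently, and treated the other Platonic solids. They also proved that the $d$-cube has no acute triangulation for $d\ge4$.

Whether every polyhedron, or even every tetrahedron, has an acute triangulation is asked in [VHZG, §5]. It is the first problem on Křížek's list [Kr]. To my knowledge it has remained open. We answer it.

**Theorem.** *Any finite collection of Euclidean tetrahedra with ordered vertices can be acutely triangulated, with the following compatibility. Whenever the order-preserving affine map between two of their edges or triangular faces is an isometry, it matches the induced subdivisions.*

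**Corollary.**

1. *Every three-dimensional polyhedron $P\subset\mathbb R^3$, convex or not, has an acute triangulation. It can be chosen to conform to any finite set of points, segments and polygons in $P$.*
2. *There are $\varepsilon,C>0$, depending on $P$, such that for all small $h$ there is a triangulation of $P$ with edge lengths in $[h,Ch]$ and dihedral angles at most $90^\circ-\varepsilon$.*
3. *Any simplicial complex of Euclidean tetrahedra with finitely many congruence classes has a subdivision whose dihedral angles are uniformly below $90^\circ$.*

*Proof.* For (3), order the vertices and apply the theorem to the finitely many ordered shapes. For (1), apply (3) to any conforming triangulation. For (2), the $n$-fold Freudenthal subdivisions [Fr] of a fixed triangulation, rescaled by $n$, use a finite set of shapes independent of $n$. ∎

Together with [BZ] and [KPP], this shows that all convex $d$-polytopes have acute triangulations if and only if $d\le3$. The MidNormal surfaces of [HT] cut their tiling into cells of finitely many shapes. So, by (3), one finite lookup table meshes the solids they bound, at every scale, with an absolute dihedral bound below $90^\circ$. The proof gives no practical bound on $\varepsilon$ or on the number of tetrahedra.

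**Plan.** We cover the edges of a tetrahedron by balls, which can be filled by coning. We mesh a thin collar of the remaining region using orthogonal spheres from a hyperbolic tiling (§§6–7). This leaves a handlebody with a prescribed boundary mesh, which we fill layer by layer (§§3–5).

**Earlier ideas used.** Orthogonal circles and right-angled hyperbolic polyhedra were related to acute triangles in [Ma, KW]. The 600-cell, dual to our hyperbolic tile, is used in [KPP]. The slab in Lemma 5 is a version of the Frank–Kasper Z structure used in [ESU]. Vertices of degrees five and seven are used as in [CM] and as in the theory of crystal dislocations. Our coning of unions of balls is the decomposition of [Ed].

## 2. Two elementary lemmas

A *positive chain* is a finite formal sum of nondegenerate, positively oriented tetrahedra. An *acute chain* is a positive chain of acute tetrahedra. We write $*$ for the join.

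**Lemma 1.** *If the boundary of a positive chain lies in the boundary of a tetrahedron $\sigma$ and represents its fundamental class, then the chain triangulates $\sigma$. The analogous statement holds for planar Jordan polygons.*

*Proof.* The number of tetrahedra covering a generic point is the winding number of the boundary about it. So they tile $\sigma$, and each triangle not in $\partial\sigma$ is a face of exactly two. Any two tetrahedra containing a point $x$ are connected through shared triangles containing $x$. Hence the smallest face containing $x$ is the same in both. ∎

**Lemma 2.** *The following simplices are acute.*

- **(S1)** *A simplex with squared edge lengths $w_i+w_j$, where all $w_i>0$.*
- **(S2)** *A tetrahedron with two perpendicular opposite edges, whose common perpendicular has length $D$ and divides them internally into lengths $p,q$ and $r,s$, where $D^2>\max(pq,rs)$.*
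- **(S3)** *A tetrahedron with an acute base of circumradius $\rho$ and apex at height $D$ over the circumcentre, where $D^2\cos Z>\rho^2\cos X\cos Y$ for each labelling $X,Y,Z$ of the base angles.*

*Proof.* A simplex is acute exactly when its outward facet normals, or equivalently the gradients of its barycentric coordinates, have negative pairwise inner products.

For (S1), take vertices $\sqrt{w_i}\,e_i$. The gradients are positive multiples of $e_i-n_in$, where the unit normal $n$ to the affine span has positive entries.

For (S2), the outward normals are $(0,D,-r)$, $(0,-D,-s)$, $(D,0,p)$ and $(-D,0,q)$.

For (S3), the lateral normals are $(D\nu_X,\rho\cos X)$, where $\nu_X$ is the outward unit normal of the side opposite $X$, and $\nu_X\cdot\nu_Y=-\cos Z$. ∎

## 3. Planar triangulations of uniform size

Fix $\beta\in[45^\circ,48^\circ]$. Let $I_\beta$ be the set of isosceles triangles with legs of length 1 and apex angle in $[\beta,72^\circ]$. A triangle is *$\eta$-good* if its side lengths are within $\eta$ of those of a member of $I_\beta$.

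**Lemma 3.** *Let $Q$ be a Jordan polygon whose sides are segments or circular arcs and whose angles lie in $[2\beta,180^\circ]$. For every $\eta>0$ there is $\eta'>0$ with the following property. Let $\lambda>1/\eta'$, and divide each side of $\lambda Q$ into equal arcs of length within $\eta'$ of 1. Then the polygon spanned by the division points has an $\eta$-good triangulation with no other boundary vertices. One $\eta'$ works for all polygons sufficiently $C^1$-close to $Q$.*

*Proof.* The last assertion follows from the rest by applying a nearly isometric map that is linear in arclength on each side. It suffices to obtain $O(\eta)$-good triangles.

Let $\Lambda=\mathbb Z[\omega]$, $\omega=e^{i\pi/3}$, with its equilateral triangulation. A *frame* is an orientation-preserving linear map taking the triangles of $\Lambda$ to members of $I_\beta$. Frames form a compact set in which any two are joined by a path of bounded length. The rotation group $C_6$ of $\Lambda$ acts on them.

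A *phase* is a locally Lipschitz map $\Phi$ from a planar region to $\mathbb R^2/\Lambda$. Where $|d\Phi-A^{-1}|\le\eta$ for a frame $A$, the points of $\Phi^{-1}(0)$, joined as in $\Lambda$, form an $O(\eta)$-good triangulation.

**Step 1: filling a dislocation.** We claim the following for all $r$ large enough in terms of $\eta$. Suppose that $|d\Phi-A^{-1}|\le\eta$ on $r\le|x|\le100r$, and that the period of $\Phi$ around this annulus is a unit vector of $\Lambda$. Then its triangulation outside radius $50r$ extends inward to an $O(\eta)$-good triangulation.

Take unit vectors $u_0,\dots,u_5$ in the directions
$$24^\circ,\ 72^\circ,\ 144^\circ,\ 216^\circ,\ 288^\circ,\ 336^\circ.$$
Tile the sector between $u_i$ and $u_{i+1}$ by the rhombi they span. Translate the three $48^\circ$ sectors by $e=(1,0)$. Fill the two gaps by half-strips of rhombi spanned by $e,u_1$ and by $e,u_4$. Cut every rhombus along its short diagonal. This triangulates the plane by members of $I_\beta$.

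Its $n$th ring about the origin has corners $nu_1,\dots,nu_4$, $e+(n-1)u_5$ and $e+(n-1)u_0$. Five sides have $n$ edges and one has $n-1$. Thus, away from the centre, it is combinatorially the lattice with a unit translation period.

We modify it on successive ranges of rings, using the following observation. Suppose two placements of the rings $n,\dots,2n$ differ by $O(\eta n)$, and corresponding edge vectors differ by $O(\eta)$. Then linear interpolation from one to the other across these rings changes edge vectors by $O(\eta)$. Call this *blending*.

First straighten the half-strips. Let the unit vector $e_n$ turn at constant speed from $e$ to $u_0$ as $n$ runs from a large $n_0$ to $2n_0$, and be constant otherwise. For $j,k\ge0$ with $j+k>0$, move $e+ju_0+ku_1$ by
$$\frac{k}{j+k}(e_{j+k}-e).$$
Edges in this sector change by $O(1/n_0)$, while the apex angle in the half-strip passes from $72^\circ$ to $48^\circ$. Treat the other half-strip symmetrically. Far out, we can now blend into the placement in which ring $n$ is the hexagon with corners $nu_i$ and evenly divided sides.

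Next let the $u_i$ vary with $n$, by at most $\eta/n$ per ring. Since $\sum1/n$ diverges, we can first equalize the six angles and then follow a path of frames until $u_i=A\omega^{i+j}$. Choose $j$ so that the translation period is that of $\Phi$. A final blend, on rings $10r$ to $20r$, proves the claim.

**Step 2: a frame field.** At each corner of $Q$, draw short segments dividing its angle into two or three equal angles in $[\beta,72^\circ]$. We may also draw small disjoint interior stars with five or seven equally spaced rays. Let $G$ be the union of these segments and $\partial Q$.

We construct a field of frames modulo $C_6$ that is continuous on $Q$ cut open along $G$. Along $G$, the unit tangent will be the image of a unit vector of $\Lambda$.

In a sector of angle $\alpha$ at a corner or star, take $A1$ and $A\omega$ to be unit vectors whose angle changes from $\alpha$ to $60^\circ$ as we move outward. Interpolate their direction across the sector so that $A1$ is tangent to its first side and $A\omega$ to its second. On the outer arcs of these sectors the frames are rotations, and they agree modulo $C_6$ across the rays. Along the rest of $\partial Q$, use rotations aligned with the tangent.

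It remains to extend a map into the circle $SO(2)/C_6$. The obstruction is one integer. Stars with five and seven rays change it by one in opposite directions, so we can make it vanish.

**Step 3: realizing the field.** Take $r\ll M\ll\lambda$. Uniformly subdivide a fixed smooth triangulation of $Q$ containing $G$. This divides $\lambda Q$ into uniformly nondegenerate triangular cells of size comparable to $M$. Move their boundary vertices by $O(1)$ to prescribed division points, and straighten their edges. As $\lambda\to\infty$ with $M$ fixed, the frame on each cell is constant up to $o(1)$. Choose a representative $A$ for it.

Set $\Phi=0$ at the cell vertices. Along each cell edge, with vector $v$, let $\Phi$ increase linearly by a lattice vector within distance 2 of $A^{-1}v$. Make this choice once per edge, transferring it to the other cell by the appropriate element of $C_6$. On $G$, choose a multiple of the unit lattice vector from Step 2. On $\partial Q$, choose the multiple that counts the prescribed arcs.

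The increments around a cell sum to a bounded lattice vector. Write it as a sum of boundedly many unit vectors $b_j$. Choose points $x_j$ in the cell, at distances comparable to $M$ from each other and from its boundary. On that boundary,
$$\Phi(x)=A^{-1}x+\sum_j\frac{b_j}{2\pi}\arg(x-x_j)+\psi(x),$$
where $\psi$ is single-valued and $O(1/M)$-Lipschitz. Extend $\psi$ over the cell with such a bound. Then $|d\Phi-A^{-1}|\le\eta$ outside the discs of radius $r$ about the $x_j$. Fill these holes by Step 1.

The triangulations agree across cell edges, because $C_6$ preserves the lattice triangulation. Along $G$, both sides have the same edge path. Finally, move the boundary vertices by $o(1)$ from the chords to the prescribed points. Lemma 1 shows that the result is a triangulation. ∎

## 4. Joining surface meshes

### Conventions

We now consider families indexed by $h\to0$. Constants in $O(\cdot)$ and $\asymp$ may depend on all earlier choices, but not on $h$.

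A family of simplices is *uniformly acute* if its edges have length $\asymp h$ and its angles stay uniformly below $90^\circ$. Such a family has a positive *tolerance* $\eta$: moving its vertices by at most $\eta h$ preserves uniform acuteness and orientation. These are also preserved by a displacement $h\,w(x)$, for any fixed continuous vector field $w$.

Let $S\subset\mathbb R^3$ be a closed $C^1$ surface with unit normal $\nu$. A *mesh* on $S$ is a family of uniformly acute triangulated surfaces, with vertices within $o(h)$ of $S$, that project homeomorphically onto $S$ along a fixed transverse field. On a ball of radius $O(h)$, the surface is flat up to $o(h)$. We therefore perform local constructions in the plane and transfer them to $S$ with error $o(h)$.

A *net* is a family of embedded graphs on $S$ such that:

- the edges have length $\asymp h$ and are straight up to $o(h)$;
- each vertex is at distance at least $ch$ from all nonincident edges, for some $c>0$;
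- consecutive edges at a vertex make an angle of at most $180^\circ+o(1)$.

A net is *full* if its cells have diameter $O(h)$. The rescaled cells of a full net are precompact, and their limits are nondegenerate convex polygons. A mesh *contains* a net if each edge of the net is, up to $o(h)$, an edge path of the mesh.

Joining the circumcentres of adjacent triangles of a mesh $T$ gives a full net $V(T)$, its Voronoi net. Its angles are supplementary to those of $T$, so they stay uniformly above $90^\circ$.

**Lemma 4.**

*(a) Every full net is contained in a mesh.*

*(b) Given a net $G$, a mesh $T$ and $\eta>0$, we can move the vertices of $T$ by at most $\eta h$ to get a mesh $T'$ such that the overlay $G\cup V(T')$ is a full net.*

*(c) For every mesh $T$ there is $\beta>45^\circ$ with the following property. Given $\eta>0$ and a continuous function $u>0$ on $S$, there are $\delta>0$ and a mesh containing $V(T)$ whose triangles are $\eta$-good in the local unit of length $\delta u h$.*

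*Consequently $S$ has a mesh, and every net is contained in a mesh.*

*Proof.* For (c), choose $\beta\in(45^\circ,48^\circ]$ with $2\beta$ below all angles of $V(T)$. Divide each edge evenly with spacing as close as possible to $\delta uh$, and apply Lemma 3 to each cell. By compactness, one small $\delta$ works for all cells.

For (a), put a disc of radius $\rho h$ about each vertex, with $\rho$ small. Each cell minus these discs is a right-angled curvilinear polygon. Divide its sides with spacing about $\delta h$, where $\delta\ll\rho$, and apply Lemma 3 with $\beta=45^\circ$. Cone the divided circles to their centres. The resulting isosceles triangles are uniformly acute.

For (b), assume $\eta$ is below the tolerance of $T$. Move the vertices independently and uniformly in tangential discs of radius $\eta h$. The bad events are that a vertex of one net lies within $ch$ of an edge of the other. Each depends on at most four vertices of $T$, and is independent of all but boundedly many other events of positive probability.

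Their probabilities tend uniformly to zero as $c,h\to0$. Otherwise, in a planar limit, with positive probability a random circumcentre would lie on a fixed line, or a fixed point would be equidistant from two random vertices. Both events have probability zero. The Lovász local lemma therefore avoids all bad events for some fixed $c>0$. Crossing angles and distances between crossings are then bounded below at scale $h$, so the overlay is a full net.

Finally, uniform subdivisions of a $C^1$ triangulation of $S$ give a full net. The last assertions follow from (a) and (b). ∎

### An explicit slab

**Lemma 5.** *For $\beta>45^\circ$ there is $\eta>0$ such that, for every $\eta$-good triangulation $T$ of the plane, $\mathbb R^2\times[0,2.34]$ has an acute triangulation with $T$ on both boundary planes. It is given by a local rule, and its tetrahedra lie in a compact set of acute shapes.*

*Proof.* Over each vertex $v$, put points $v_0,v_1$ at heights $0,\ 0.9$. Over each circumcentre, put a point $f$ at height $0.7$. Over each edge midpoint, put a point $e$ at height $1.17$. Reflect in the plane at height $1.17$, and call the image of $v_1$ the point $v_2$.

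For an edge $uv$, let $f,f'$ belong to its two triangles and let $e$ belong to the edge. Take the tetrahedra
$$u_0v_0ff',\qquad v_0v_1ff',\qquad v_1eff'.$$
For a triangle $uvw$, let $f$ belong to it, let $e,e'$ belong to its edges at $v$, and let $e''$ belong to the third edge. Take
$$u_0v_0w_0f,\qquad fee'e'',\qquad v_1v_2ee',\qquad v_1fee'.$$
Include all relabellings and mirror images.

These fill the slab, as one sees by building upward. Cone each triangle to $f$. Flip each edge $u_0v_0$ to $ff'$. Raise $v_0$ to $v_1$. Insert $e$ over $ff'$. Flip $v_1f$ to $ee'$, and cover $f$ by $ee'e''$. The space between the resulting surface and its mirror image consists of the bipyramids about the edges $v_1v_2$.

Each tetrahedron depends on at most two adjacent triangles. By compactness it suffices to prove acuteness when these belong to $I_\beta$. Let $\alpha$ be an apex angle, and $\rho=1/(2\cos(\alpha/2))$ the circumradius. For an edge of length $2a$, let $p,q$ be its distances from the two circumcentres. Each of $p,q$ is $a$ times the cotangent of an angle greater than $45^\circ$, and has the form $\frac12\tan(\alpha/2)$ or $\rho\cos\alpha$. Hence
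$$0.146<a^2<0.346,\qquad pq<\min(a^2,\,0.1465),\qquad \rho^2<0.382.$$

- **$u_0v_0ff'$.** Apply (S2), since $0.7^2>a^2>pq$.
- **$v_0v_1ff'$.** Apply (S2), since $a^2>pq$ and $a^2>0.7\cdot0.2$.
- **$v_1eff'$.** Let $o$ be the point of $ff'$ below $e$. The triangle $ov_1e$ is perpendicular to $ff'$, and is acute because $a^2>0.2\cdot0.27$. Its squared altitude from $o$ is $0.47^2a^2/(a^2+0.27^2)$. This exceeds $pq$, because $pq(1+0.27^2/a^2)<0.1465+0.0729<0.47^2$. Apply (S2).
- **$u_0v_0w_0f$.** The quantity $\rho^2\cos X\cos Y/\cos Z$ is $\rho^2\cos\alpha$ or $\tan^2(\alpha/2)/(4\cos\alpha)$. Both are below $0.43<0.7^2$. Apply (S3).
- **$fee'e''$.** The point $f$ lies below the orthocentre of the acute triangle $ee'e''$. So (S1) applies, with weight $0.47^2-\rho^2\cos X\cos Y\cos Z\ge0.47^2-\rho^2/8>0$ at $f$.
- **$v_1v_2ee'$.** Apply (S2). Here $D$ is half an altitude of an acute triangle in $I_\beta$, and $D\ge\frac12\sin45^\circ>0.27$.

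For the remaining type, $v_1fee'$, choose coordinates
$$e=0,\quad e'=(x_1+x_2,0,0),\quad v_1=(x_1,y_1,-0.27),\quad f=(x_2,-y_2,-0.47).$$
Here $x_i,y_i>0$ and $x_1x_2=y_1y_2=:m$. Put
$$P=(y_1,-0.27),\quad Q=(-y_2,-0.47),\quad g=P\cdot Q=0.1269-m.$$
Let $P^*,Q^*$ be the dual basis to $P,Q$. Up to positive factors, the barycentric gradients are
$$(0,P^*),\quad(0,Q^*),\quad(1,-x_1P^*-x_2Q^*),\quad(-1,-x_2P^*-x_1Q^*).$$
Their inner products are negative provided that
$$0<g\max\Big(\frac{x_1}{x_2},\frac{x_2}{x_1}\Big)<\min(|P|^2,|Q|^2),\qquad m|P-Q|^2<\det(P,Q)^2.\tag{1}$$

If $v$ is the apex, then $x_1=x_2=\frac12\sin(\alpha/2)$ and $m<0.087$. Otherwise $\{x_1,x_2\}=\{\frac12\cos\alpha,\frac12(1-\cos\alpha)\}$, so $0.051<m\le0.0625$ and the ratio in (1) is below $2.42$. In both cases the middle term of the first condition lies in $(0,0.19)$. On the other hand, $|P|^2\ge0.125+0.0729$ and $|Q|^2>0.22$.

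For the second condition, let $B,C$ be the other two angles of the triangle, and put $y=y_1+y_2$. Then $y=\rho\cos(B-C)\ge\frac12$ and $y_2/y_1=\cot B\cot C<0.53$. Hence
$$m|P-Q|^2=m(y^2+0.04)<0.11y^2<(0.4y)^2<(0.47y_1+0.27y_2)^2.$$
This proves (1). ∎

### Dual cones

Let $T$ be a mesh and $R$ a radius. For a triangle $t$, let $x_t$ be the point on its positive side at distance $R$ from its vertices. For an edge $e$ between $t$ and $t'$, let $\gamma_e$ be the arc from $x_t$ to $x_{t'}$, passing over $e$, on the circle at distance $R$ from both ends of $e$.

In our applications, the arcs around each vertex $v$ bound a cell $D_v$ on the sphere of radius $R$ about $v$, and these cells form a surface dual to $T$. Given an inscribed triangulation $F$ of this surface that subdivides its arcs and cells, set
$$C(T,F)=\sum_t t*x_t+\sum_e\ \sum_{e'\text{ on }\gamma_e}e*e'+\sum_v\ \sum_{t'\text{ in }D_v}v*t'.\tag{2}$$
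Adjacent tetrahedra lie on opposite sides of their common triangle, so $\partial C(T,F)=F-T$. The first and last sums have the form (S3). The middle sum has the form (S2), with feet at the midpoints. Therefore **$C(T,F)$ is acute if $T$ and $F$ are uniformly acute and $R/h$ is large enough.**

### Changing the mesh

For meshes $T,T'$ on $S$, a *layer from $T$ to $T'$* is a uniformly acute positive chain within $O(h)$ of $S$ whose boundary is $(T'+Lh\nu)-T$, for some constant $L>0$. Layers can be stacked. They can also be reversed, by reflecting the normal coordinate.

**Lemma 6.** *Any two meshes on $S$ are joined by a layer.*

*Proof.* We first show:

$(*)$ If $F$ contains $V(T)$ and there is a layer from $F$ to itself, then there is a layer from $T$ to $F$.

Use (2) with $R=Lh$. Up to $o(h)$, a vertex $x$ of $F$ in the Voronoi cell of $v$ is lifted to height
$$\sqrt{L^2h^2-|x-v|^2}=Lh+O(h/L).$$
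For a large fixed $L$, the dual cone is uniformly acute and the error $O(h/L)$ is within the tolerance of the given layer. Place that layer on top. This proves $(*)$.

Given $T$, take $F$ from Lemma 4(c) with $u=1$. Lemma 5 gives a layer from $F$ to itself. By $(*)$ and reversal, every mesh is joined to itself.

Now take any $T,T'$. Use Lemma 4(b) to perturb $T'$ to a mesh $T''$ such that $V(T)\cup V(T'')$ is a full net. Keep the perturbation within the tolerance of a layer from $T'$ to itself, so that $T''$ is joined to $T'$. By Lemma 4(a), some mesh contains both Voronoi nets. By $(*)$, it is joined to both $T$ and $T''$. ∎

**Proposition 7.** *Let $X\subset\mathbb R^3$ be $C^1$-diffeomorphic to $S\times[0,1]$, and let $T_0,T_1$ be meshes on its two boundary surfaces. For small $h$ there is an acute chain with boundary $T_1-T_0$.*

*Proof.* Let $\tau:X\to[0,1]$ be the product coordinate, with level surfaces $S_t$. Fix $s\in[0,1]$. By Lemma 4(c), choose a mesh $A$ on $S_s$ to which Lemma 5 applies in the local unit $\delta h/|\nabla\tau|$.

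Follow a smooth vector field close to $\nabla\tau$ to obtain $C^1$ maps $\Theta_t:S_s\to S_t$. For $t$ near $s$, these are nearly isometric, and $\partial_t\Theta_t$ is close to $\nabla\tau/|\nabla\tau|^2$.

For any fixed interval $[t,t']$ sufficiently near $s$, stack copies of the slab over $A$. Place a vertex with base point $x$ and height $z$ at $\Theta_{t+z\delta h'}(x)$. Here $h'=h(1+o(1))$ is chosen so that a whole number of slabs fits. If the approximations above are within the slab's tolerance, this is a uniformly acute chain from $\Theta_t(A)$ to $\Theta_{t'}(A)$.

By compactness, finitely many such intervals partition $[0,1]$. At each division point and at both ends, insert a layer from Lemma 6 between the two meshes there. To make room for these layers, displace the stacks by fields $h\,w(x)$ with $w$ continuous. This preserves acuteness. ∎

## 5. Filling a handlebody

A smooth 3-manifold with corners is locally diffeomorphic to an octant. We call its boundary strata *faces*, *creases* and *corners*. A mesh on its boundary consists of meshes on the faces that agree along the creases, with vertices exactly on the corresponding strata.

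**Proposition 8.** *Let $U\subset\mathbb R^3$ be a handlebody such that the closure $E$ of its complement is a smooth manifold with corners. For small $h$, any mesh $T$ on $\partial U$ bounds an acute chain.*

*Proof.* We first remove the creases. Since the corners of $E$ are convex, the offset
$$S_R=\{x:\operatorname{dist}(x,E)=R\}$$
is a $C^1$ surface for small fixed $R$. It consists of parallel copies of the faces, pieces of tubes about the creases, and spherical triangles about the corners.

Construct $x_t$ and $\gamma_e$ on the side of $U$, using this $R$. The normal of $t$ differs from the face normal by $O(h)$, with a constant independent of $R$. Thus, for small $R$, the arcs over each face form a small perturbation of its Voronoi net. For an edge $e$ on a crease, the circle containing $\gamma_e$ is within $O(h^2)$ of the meridian of the tube at the midpoint of $e$. Consecutive such meridians are at distance $\asymp h$.

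The arcs, subdivided at scale $h$, therefore form a net on $S_R$ dual to $T$.

Consider a point $x=y+Rn$ of the cell dual to $v$, where $y$ is its nearest point in $E$. Then $|y-v|=O(h)$, and $v$ lies in the closure of the stratum of $y$. Hence $n\cdot(y-v)=O(h^2)$ and $|x-v|=R+O(h^2)$. So this cell is within $O(h^2)$ of the sphere about $v$.

By Lemma 4, some mesh $F$ on $S_R$ contains the net. Move its vertices by $o(h)$ onto the exact arcs and spheres. Since $R/h\to\infty$, formula (2) gives an acute chain between $T$ and $F$.

The surface $S_R$ bounds a smaller copy of $U$. This handlebody is a thickening of a smoothly embedded disc with holes, $\Sigma$. Mesh $\Sigma$ by Lemma 4(a), whose cell-by-cell proof also applies to surfaces with boundary.

Apply the construction above to both sides of $\Sigma$, treating $\partial\Sigma$ as a crease of angle zero. The two copies of its mesh cancel. We obtain an acute chain bounded by a mesh $F'$ on a small offset of $\Sigma$. The region between this offset and $S_R$ is a product, so Proposition 7 joins $F'$ to $F$. Add the three chains. ∎

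## 6. Meshes from orthogonal spheres

Hyperbolic 4-space has a regular tiling $\{5,3,3,4\}$ by compact right-angled 120-cells [Co]. Let $\Gamma$ be its full symmetry group, acting by Möbius transformations on $S^3=\mathbb R^3\cup\{\infty\}$. A *wall* is the sphere at infinity of a hyperplane containing a facet. Normalize so that the three coordinate planes and the unit sphere are walls. We use four facts.

**(W1)** Distinct walls are orthogonal or disjoint.

**(W2)** $\Gamma$ is transitive on oriented walls, and the stabilizer of an oriented wall has dense orbits in it.

**(W3)** Identify the complement of the $x_3$-axis conformally with $\mathbb H^2\times S^1$. The walls orthogonal to both $x_1=0$ and $x_2=0$ cut $\mathbb H^2$ into regular right-angled pentagons, of side length $\ell$, say. Every symmetry of this tiling extends to an element of $\Gamma$ acting trivially on $S^1$.

**(W4)** There is an absolute $c>0$ such that, in any Möbius coordinate system and for all $p,r$, some wall bounds a ball $B$ with $B(p,cr)\subset B\subset B(p,r)$.

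The first three are standard consequences of the regularity of the tiling and the compactness of its cells.

For (W4), a generic geodesic ray to $p$ crosses infinitely many facet hyperplanes. Their walls bound arbitrarily small balls with $p$ in the interior. This gives some $c$ for each configuration, and it can be chosen locally uniformly. After rescaling $B(p,r)$ to the unit ball, the configurations range over the compact space $\operatorname{M\ddot ob}(S^3)/\Gamma$. So $c$ is uniform.

A *$\Gamma$-atlas* on a manifold with corners in $\mathbb R^3$ consists of smooth charts into $S^3$ that take faces into walls and whose transition maps are locally in $\Gamma$. Its *distortion* is the supremum of the ratio of the largest to the smallest singular value of the chart differentials.

**Lemma 9.** *There is an absolute $\varepsilon_0>0$ with the following property. If a compact manifold with corners $K$ has a $\Gamma$-atlas of distortion less than $1+\varepsilon_0$, then for small $h$ there is an acute chain bounded by a mesh on $\partial K$.*

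*Moreover, suppose some pairwise disjoint faces are marked. The mesh on each marked face can be chosen to depend only on $h$ and the restriction of the atlas to that face.*

*Proof.* Use finitely many charts, each followed by a Möbius map so that $K$ is locally an orthant bounded by at most three coordinate planes. Consider small balls, bounded by walls, that meet the interior of $K$. These are defined independently of the chart. By (W1), each is centred on every bounding plane it meets.

Define the *size* of such a ball to be the Euclidean diameter of its trace on $K$. If it meets a marked face, use its trace on that face instead. Select the balls that are maximal under inclusion among those of size at most $h$.

Where a chart has scale factor about $\lambda$, size is within an absolute factor of radius divided by $\lambda$. By (W4), the selected balls cover $K$ and have radii in $[\lambda h/C,C\lambda h]$, with $C$ absolute. By (W1) and maximality, any two are orthogonal or disjoint. These properties persist when we reflect in the bounding planes.

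In a chart, take the weighted Delaunay subdivision of the centres, which is dual to the power diagram. Since the balls cover, all balls belonging to a Delaunay cell contain its dual vertex. They are therefore pairwise orthogonal, so $|c_i-c_j|^2=r_i^2+r_j^2$. Thus every cell is a simplex of type (S1), in an absolute compact set of acute shapes.

Conversely, let some selected balls be pairwise orthogonal. Put $o=\sum\mu_ic_i$, where $\mu_i$ is proportional to $r_i^{-2}$ and $\sum\mu_i=1$. Then $|o-c_i|^2-r_i^2$ has the same negative value for all $i$. Any other selected ball, with centre $c$ and radius $r$, satisfies $|c-c_i|^2\ge r^2+r_i^2$. Hence
$$|c-o|^2=\sum_i\mu_i\big(|c-c_i|^2-|c_i-o|^2\big)>r^2.$$
So the given balls span a Delaunay face. The triangulation is therefore the nerve of the cover, and its combinatorics is independent of the chart. No edge crosses a bounding plane, since balls strictly on opposite sides are disjoint. The strata are thus subcomplexes.

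For each ball, take as its vertex in $K$ the preimage of its centre in one chart. This lies on the correct stratum, and different charts give points $O(h^2)$ apart. Join these vertices by straight simplices. Up to $o(h)$, each is the image of one of the acute shapes above under a linear map of distortion less than $1+\varepsilon_0$. For small $\varepsilon_0$, they are uniformly acute and coherently oriented.

For balls meeting a marked face, size, inclusion and intersection can all be read from their traces on that face. Choose their vertices using charts of that face alone. This proves the last assertion. ∎

**Proposition 10.** *Let $N\subset\mathbb R^3$ be a manifold with corners that is a handlebody. The conclusions of Lemma 9 hold for $N$ even if the atlas is given only on a neighbourhood of $\partial N$.*

*Proof.* Within that neighbourhood, choose a smooth product $S\times[-1,2]$ parallel to the boundary, with coordinate $\tau$ increasing inward. Apply the local construction of Lemma 9 there at a small fixed scale $h_0$. Let $Y$ be the union of the selected balls whose vertices have $0\le\tau\le1$.

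By the nerve theorem, $Y$ is homotopy equivalent to the full subcomplex on those vertices. This subcomplex is a deformation retract of $\{0\le\tilde\tau\le1\}$, where $\tilde\tau$ is the piecewise linear interpolant of $\tau$. That set is a product, since $\tilde\tau$ increases along the product lines. These equivalences move points by $O(h_0)$. Hence the projection $Y\to S$ is a homotopy equivalence, and $Y$ deformation retracts to its subset $S\times\{1/2\}$.

Let $Z$ be the handlebody inside $S\times\{1/2\}$, and put $U=Y\cup Z$. Then $U$ deformation retracts to $Z$. Its boundary consists of pieces of walls meeting orthogonally in the charts, with at most three at a point.

So $U$ is a compact 3-manifold with the homotopy type of a graph. Its complement is connected by Alexander duality, and hence it is irreducible. A compact orientable irreducible 3-manifold with nonempty boundary and free fundamental group is a handlebody [He, Theorem 5.2].

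Now $K=\overline{N\setminus U}$ is a manifold with corners with a $\Gamma$-atlas. Apply Lemma 9 to $K$, and fill the resulting mesh on $\partial U$ by Proposition 8. ∎

## 7. Proof of the theorem

We remove balls from each given tetrahedron $\sigma$ so that Proposition 10 applies to the remainder. Fix $\varepsilon\ll\varepsilon_0$. All choices on triangular faces are made once for each isometry class of ordered triangles.

### Step 1. Cover the edges

Put a ball of the same small radius $\rho$ at every vertex. Take a large integer $m\equiv1\pmod4$. Along an edge of length $L$, centre $m$ further balls of radius $r$, where
$$2\sqrt{\rho^2+r^2}+(m-1)\sqrt2\,r=L.$$
Space them so that consecutive balls, including the vertex balls, are orthogonal. For large $m$, all other pairs are disjoint, and a ball meets only those faces of $\sigma$ that contain its centre.

Removing the interiors of these balls leaves a 3-ball $N$ with right-angled corners. It has four flat faces, which are pairwise disjoint and have $3(m+1)$ sides each. It also has a hexagonal face on each vertex sphere and a quadrilateral face on each other sphere.

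Give the flat faces colour 3. Colour the spheres alternately 1 and 2 along each edge, with the vertex spheres coloured 1. Every corner of $N$ sees all three colours. We will map the faces of colour $i$ into the wall $x_i=0$.

### Step 2. Map the creases

Near each corner, choose an orientation-preserving, colour-preserving Möbius map taking $N$ to the positive octant, with the corner going to $0$ or $\infty$. The cyclic order of the colours determines which point is used, so the two ends of a crease go to different points.

Extend these maps along each crease to an immersion into the corresponding coordinate circle. Let it run along the positive half-axis, possibly with one additional full turn. We use additional turns only on creases between two spheres.

These choices can be made on the flat faces first. A Möbius map on a flat face extends uniquely to a specified side. If a tetrahedron requires the opposite orientation, compose all data on that face with inversion in the unit sphere, which belongs to $\Gamma$.

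Consider a face with $2k$ sides, of which $b$ have an additional turn. We arrange that
$$k-1+b\quad\text{is even.}\tag{3}$$
Before turns are added, this holds for the hexagons, and for the flat faces because $m\equiv1\pmod4$. It fails for the $6m$ quadrilaterals. Pair these up and join each pair by a path in the connected adjacency graph of the spherical faces. Add a turn on each crease crossed an odd number of times.

### Step 3. Map the faces, with branch points in pairs

Represent a face $F$ stereographically as a planar Jordan polygon with coordinate $z$. On its target wall, use a compatible complex coordinate whose pole is off the two coordinate circles.

Extend the boundary map to a smooth map $g$ near $\partial F$ that equals the chosen Möbius maps near the corners and satisfies
$$\bar\partial g=O\big(\operatorname{dist}(\cdot,\partial F)^3\big).$$
To do so, straighten each side and prescribe the normal derivatives by the Cauchy–Riemann equations.

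We can make $g$ holomorphic on an annulus just inside $\partial F$. Cut off $\bar\partial g$ between distances $3d$ and $4d$ from $\partial F$, and let $u$ be its Cauchy transform. Then $|u|=O(d^3)$ and $|\nabla u|=O(d^2)$. Subtract $\chi u$ from $g$, where $\chi$ rises from 0 to 1 between distances $d$ and $2d$. This changes $g$ by $O(d^2)$ in $C^1$ and makes it holomorphic between distances $2d$ and $3d$.

The boundary map goes $k$ times around a quadrant, with $b$ full circles inserted. So the winding number of $g'$ around the annulus is congruent to $k-1+b$ modulo 2. By (3), we have $g'=f^2$ there, with $f$ holomorphic.

Choose $p$ in the disc enclosed by the annulus. By Runge's theorem, $f$ is a uniform limit, on a closed subannulus, of Laurent polynomials $f_j$ in $z-p$. We may assume $\oint f_j^2\,dz=0$. Indeed, choose a Laurent polynomial $q$ with $\oint fq\,dz\ne0$. Since $\oint f^2\,dz=0$, the equation $\oint(f_j+tq)^2dz=0$ has a solution $t\to0$.

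Thus $f_j^2$ has a rational primitive $g_j$, with $g_j\to g$ in $C^1$ on the subannulus. For large $j$, join $g$ to $g_j$ there by a cutoff, and use $g_j$ inside. We obtain a map, again called $g$, from $F$ to its wall, with the prescribed boundary values. It has distortion less than $1+\varepsilon$ away from finitely many interior branch points. Since $g_j'$ is a square, **every local degree is odd**, including at the pole.

Near a branch point, choose holomorphic coordinates in which $g=z^{2n-1}$. Using a cutoff, replace it by
$$(2n-1)\int_0^z(t^2-\delta^2)^{n-1}\,dt.$$
As $\delta\to0$, the added distortion tends to zero. The branch point splits into two points $a,b$, arbitrarily close together, each of local degree $n$.

We now put both points in a normal form. In the stereographic coordinate, let $\zeta=(z-a)/(z-b)$, regarded as taking values in the wall $x_3=0$. By (W2), an arbitrarily small change near $a$ makes $g(a)=\gamma_a(0)$, where $\gamma_a\in\Gamma$ carries that wall holomorphically onto the target wall. Then
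$$\gamma_a^{-1}g=\zeta^n e^{\varphi(\zeta)}$$
with $\varphi$ holomorphic near 0. Replace $\varphi$ by $\chi\varphi$, where $\chi$ vanishes near 0, equals 1 outside a small disc, and has $|\zeta||\nabla\chi|$ arbitrarily small. Such a cutoff exists because $\int_0 dr/r$ diverges. Do the same at $b$.

The total distortion is still below $1+2\varepsilon$, and now
$$g=\gamma_a(\zeta^n)\ \text{ near }a,\qquad g=\gamma_b(\zeta^n)\ \text{ near }b.\tag{4}$$

### Step 4. Remove each pair by an arch of balls

Extend $\zeta$ to a Möbius map taking the side of $F$ containing $N$ to $x_3>0$. Use the coordinates $\mathbb H^2\times S^1$ of (W3). The plane $x_3=0$ corresponds to a line $L_0$ of the pentagon tiling. On it, $\zeta=e^{t+i\theta}$, where $t$ is arclength, and the tiling vertices have $t\in\ell\mathbb Z$.

Let $\Pi$ be the row of $2j$ pentagons on the positive side of the segment $|t|\le j\ell$ of $L_0$. It is a convex right-angled polygon. The half-plane beyond each of its other sides corresponds to a round ball. Remove the interiors of these balls from $N$.

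Consecutive balls are orthogonal, and the others are disjoint. The first and last are orthogonal to $F$. For large $j$, they cut out discs about $a,b$ inside the neighbourhoods in (4). The remaining balls miss $F$.

All the balls omit a neighbourhood of $\zeta=1$ that is independent of $j$. In the original coordinates they therefore lie within $O(|a-b|)$ of $a$. So we can keep the arches disjoint from one another and from all other faces and balls.

The complement of an arch in the ball $x_3\ge0$ is the solid torus $\Pi\times S^1$. Removing all arches therefore turns $N$ into a boundary connected sum of solid tori. Call this handlebody $N'$.

It remains to map the new faces. Parametrize $\partial\Pi$ by arclength $t$. Let $c$ be a polygonal path in $\mathbb H^2$, starting at a tiling vertex along a tiling line, with the same turns as $\partial\Pi$ and with every side $n$ times as long. It follows lines of the tiling. The map
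$$(t,\theta)\longmapsto\big(c(nt),\,n\theta\big)$$
is locally injective, is conformal on each face, and takes adjacent faces into orthogonal walls. The path $c$ need not close up, but by (W3) the resulting local maps agree up to $\Gamma$. On the side in $L_0$, the map is $\zeta^n$ up to $\Gamma$, so it is compatible with (4).

We now have charts on all of $\partial N'$, with no branch points and with transitions in $\Gamma$.

### Step 5. Enlarge the balls and thicken the charts

Multiply the radii of all removed balls by the same factor, slightly greater than 1. If two balls with centres $u,v$ meet and $x$ lies on both spheres, then the triangle $uvx$ is now acute.

The new remainder $N''$ is diffeomorphic to $N'$ by a face-preserving map arbitrarily $C^1$-close to the identity. Choose it on the flat faces first, and use it to transport the boundary charts.

Each boundary chart is continuous and smooth on each face, so it extends smoothly to a neighbourhood in $N''$. At a crease or corner, its differential is determined by the faces. It has distortion $1+O(\varepsilon)$, since the dihedral angles are nearly right in the source and right in the target. Along a face, choose the normal derivative to be nearly normal to the wall, on the prescribed side, and of nearly the tangential length.

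These conditions on the normal derivative can be taken convex and Möbius-invariant. We can therefore patch the extensions with cutoffs, one chart at a time, keeping the same transition elements. Those elements satisfy the cocycle condition, because a Möbius map is determined by its restriction to a piece of a sphere and a choice of side.

On a sufficiently thin neighbourhood of $\partial N''$, this gives a $\Gamma$-atlas of distortion less than $1+\varepsilon_0$.

### Step 6. Assemble

Apply Proposition 10 to $N''$ with its flat faces marked. For all small $h$, we obtain an acute chain bounded by a mesh $T$ on $\partial N''$.

Fill the balls by adding the following tetrahedra:

- $v*t$, for each triangle $t$ of $T$ on the sphere with centre $v$;
- $[u,v]*e$, for each edge $e$ of $T$ on the crease between the spheres with centres $u,v$.

The first are acute for small $h$ by (S3). The second are acute for small $h$ by (S2): the edge $e$ is perpendicular to $uv$, its length tends to zero, and the triangle $uvx$ of Step 5 is acute.

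As in (2), the lateral triangles cancel in pairs, and the spherical part of $T$ cancels too. The remaining boundary lies in $\partial\sigma$. On each triangular face of $\sigma$, it consists of the mesh of the flat face, the cones from the centres over its boundary edges, and the triangles $uvx$ at its corners. This is a positive planar chain whose boundary is the perimeter of the face, subdivided at the centres. By Lemma 1, it triangulates the face. By Lemma 1 again, the whole chain is an acute triangulation of $\sigma$.

Use the same small $h$ for all the given tetrahedra. The subdivision of an edge depends only on its length. The subdivision of a triangular face depends only on the data chosen for that ordered triangle, by the marked-face assertion of Proposition 10. This is the required compatibility. ∎
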